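\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\gA}{\mathfrak{A}}
\newcommand{\gB}{\mathfrak{B}}
\newcommand{\gK}{\mathfrak{K}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gj}{\mathfrak{j}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fl}{\overline{\mathbf{F}}_\ell}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
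\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rad}{rad}

\title[Linking orders and Jacquet-Langlands]{Linking orders and the Jacquet-Langlands correspondence over $\overline{\Z}[1/p]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_1$ and $A_2$ be central simple algebras of the same degree over a non-Archimedean local field of residue characteristic $p$. We determine exactly when the Jacquet-Langlands correspondence is induced by an equivalence between blocks of smooth representations of $A_1^\times$ and $A_2^\times$ over $\overline{\Z}[1/p]$, compatible with the action of the center. For the blocks of an endo-class $\Theta$, this happens if and only if the degree of $\Theta$ kills $\inv A_1-\inv A_2$. The equivalence is then built from an order $\LL\subset A_1\times A_2$ and a finite-dimensional representation $\rho$ satisfying a Fourier identity on $\LL$. This extends Weinstein's construction for cuspidal complex representations of $\GL_2$ to all degrees, to non-cuspidal representations and to integral coefficients. When the condition fails, even the derived categories are inequivalent over the center.
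\end{abstract}

\maketitle

\section{Introduction}

Fix a non-Archimedean local field $F$ of residue characteristic $p$, and central simple $F$-algebras $A_1$, $A_2$ of degree $n$. Put $G_i=A_i^\times$. Write $A_i$ as an algebra of $r_i\times r_i$ matrices over a division algebra, and put $\eps=(-1)^{r_1-r_2}$. The Jacquet-Langlands correspondence \cite{JL,Rog,DKV,Bad02} is the bijection between the discrete series of $G_1$ and $G_2$ which multiplies characters by $\eps$.

For $n=2$, Weinstein \cite{Wei} realized the cuspidal part of this bijection inside representations of $G_1\times G_2$. He defined ``linking orders'' $\LL\subset A_1\times A_2$, and representations $\rho$ of groups containing $\LL^\times$. An irreducible representation $\pi_1\otimes\check\pi_2$ contains some $\rho$ exactly when $\pi_1$ and $\pi_2$ are cuspidal and correspond, and a finite Fourier identity for $\rho$ accounts for the epsilon factors. Related constructions for special families in higher degree appear in \cite{BW,Tok}.

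Explicit descriptions of the bijection were obtained in level zero \cite{SZ}, for essentially tame cuspidal representations \cite{BH11}, for totally wild ones with $p$ odd \cite{BH05,BH17}, and for simple supercuspidals \cite{IT}. S\'echerre-Stevens \cite{SS19} and Dotto \cite{Dot} determined it in general up to an unramified twist. It preserves congruences modulo $\ell\neq p$ \cite{Dat,MS17}. At the level of categories, Chinello \cite{Chi} reduced blocks over an algebraically closed field to level zero, and Dat and Fintzen \cite{DF} did so over $\overline{\Z}[1/p]$ for tame groups.

Here we ask whether the correspondence is induced by an equivalence of categories over $R=\overline{\Z}[1/p]$. The blocks over $R$ which contain discrete series are the categories $\Rep_R(G_i)_\Theta$, where $\Theta$ is an endo-class of degree dividing $n$. The answer is governed by the condition
\begin{equation}\label{star}
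\deg(\Theta)\,(\inv A_1-\inv A_2)=0\quad\text{in }\Q/\Z.
\end{equation}
If $E$ is a parameter field for $\Theta$, this says that the centralizers of $E$ in $A_1$ and $A_2$ are the same algebra $B$.

When Eq.~\ref{star} holds, we glue orders of $A_1$ and $A_2$ along a maximal order of $B$ to obtain a linking order $\LL$, and we define a representation $\rho$. A quotient $\Pi$ of the representation induced from $\rho$ is the kernel of an equivalence
$$\Psi\colon\Rep_R(G_2)_\Theta\longrightarrow\Rep_R(G_1)_\Theta.$$
This equivalence induces the Jacquet-Langlands correspondence. More generally, for irreducible complex $\pi_i$ in these blocks, $\pi_1\otimes\check\pi_2$ is a quotient of $\Pi$ exactly when $\pi_1$ and $\pi_2$ have the same Langlands parameter. If one of them is cuspidal, this happens exactly when $\pi_1\otimes\check\pi_2$ contains $\rho$. For nontrivial $\Theta$, the Fourier transform of $\rho^{-1}$ is a multiple of $\rho$, with sign $\eps$. All this is Theorem~\ref{construction}, which has no restriction on $n$, $p$ or the characteristic of $F$.

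The construction cannot be pushed further. When Eq.~\ref{star} fails, there is no $R[F^\times]$-linear equivalence between the two blocks, nor between their derived categories (Theorem~\ref{main}). Theorem~\ref{allblocks} gives the criterion for blocks without discrete series. For $\GL_2(F)$ and the quaternion algebra, Eq.~\ref{star} selects the twists of the representations containing a simple stratum. The level zero part of \cite{Wei} therefore does not extend to its block, although its statement for cuspidal complex representations holds in every degree (Cor.~\ref{allcuspidal}).

Several ingredients are borrowed. Besides linking orders, we rely on Chinello's isomorphism of Hecke algebras, which we show to be integral. The comparison of inner forms by conjugation over the maximal unramified extension comes from \cite{BH05,BH17}. We combine it with a count of commuting pairs as in Shintani descent, with Henniart's method of testing characters on very regular elements \cite{Hen}, and with a passage to larger groups suggested by \cite{SS19}. The obstruction is a twisted periodicity of $\Ext$ groups modulo a suitable prime. That the Hasse invariant affects $\Ext^1$ between modular supercuspidal representations was observed by Drevon and S\'echerre \cite{DS}.

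Unlike \cite{Wei}, we assume the existence of the correspondence, and each of our orders serves one endo-class rather than a whole stratum. Over $\overline{\Z}_\ell$ the blocks split further, and we do not classify the equivalences between these smaller pieces.

\section{Preparations: The representation theory of $A^\times$}

\subsection{Basic Notations}

For a local field or division algebra $E$ we write $\OO_E$, $\varpi_E$, $\kk_E$ for its integers, a uniformizer and its residue field. Fix a character $\psi$ of $F$ of level one. Let $A$ be a central simple $F$-algebra of degree $n$, let $G=A^\times$, and let $\nu=|\Nrd|_F$. Characters of the center are viewed as characters of $G$ through $\Nrd$. Representations are smooth, $\ind$ is compact induction, and the Jacquet functors $r_P$ are normalized.

The ring $R\subset\C$ is a B\'ezout domain, so finitely generated projective $R$-modules are free. It is integrally closed in $\C$, so $\C^\times/R^\times$ is torsion-free. An $R$-linear equivalence extends to representations over any $R$-algebra.

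\subsection{Simple Characters and Blocks}

Let $\Theta$ be an endo-class \cite{BSS}, represented by a family of simple characters which are attached to an element $\beta$ and related by transfer. Put $E=F[\beta]$, so that $\deg\Theta=[E:F]$, and let $e$, $f$ be the ramification index and residue degree of $E/F$. The trivial endo-class has $\beta=0$.

Suppose $m=n/\deg\Theta$ is an integer, and embed $E$ in $A$. Its centralizer is $B=M_g(D)$, where $D$ is a division algebra of degree $d=m/g$ over $E$. We have $\inv B=\deg(\Theta)\inv A$. We may write $A=M_g(A(1))$ with $D\subset A(1)$. For $k\geq1$ put $A(k)=M_k(A(1))$ and $G(k)=A(k)^\times$. Everything below applies to each $A(k)$, and we usually suppress $k$.

Put $\gB=M_g(\OO_D)$, $U=1+\rad\gB$ and $\gK=D^\times\gB^\times$. Let $\gA$ be the hereditary order of $A$ normalized by $\gK$, with radical $\gP$. Then $\gP\cap B=\rad\gB$. We use the following results.

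\smallskip\noindent
(S1) \cite{Sec1,Sec2}. There are multiplicatively closed lattices $\gh\subset\gj\subset\gP$ containing $\rad\gB$, which are $\gB$-bimodules normalized by $\gK$. Put $H=1+\gh$ and $J=1+\gj$; these are usually written $H^1$ and $J^1$. The simple character $\theta$ of $H$ is normalized by $\gK J$. There is a unique irreducible representation $\eta$ of $J$ containing $\theta$. Its intertwining is $JB^\times J$, its nonzero intertwining spaces are lines, and $JyJ\cap B^\times=UyU$ for $y\in B^\times$. If $\beta\neq0$, then $\beta\gA=\gP^{-l}$ with $l\geq1$, and $\theta(1+x)=\psi(\trd\beta x)$ for $x\in\gP^l\subset\gh$.

\smallskip\noindent
(S2) \cite[\S3]{Chi}. Let $\HH$ be the convolution algebra of compactly supported $\eta$-biequivariant functions $G\to\End_\C\eta$. Let $\HH_0=\C[U\backslash B^\times/U]$, with basis the characteristic functions $f_y$ of the double cosets $UyU$. There is an algebra isomorphism $t\colon\HH_0\to\HH$ which is \emph{support-preserving}, meaning that $t(f_y)$ has support $JyJ$.

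\smallskip\noindent
(S3) \cite[\S5]{SS08}, \cite[\S2]{MSt}. Let $P\subset G(k)$ be a standard parabolic subgroup with Levi factor $M=\prod G(k_j)$. The group $J_P=H(J\cap P)$ has an Iwahori decomposition with middle factor $J_M=\prod J(k_j)$. The representation $\eta$ is induced from a representation $\eta_P$ of $J_P$ which is trivial on the unipotent factors and equals $\eta_M=\bigotimes\eta(k_j)$ on $J_M$.

\smallskip\noindent
(S4) Consider two algebras $A_1$, $A_2$, and a finite unramified extension $L/F$ of sufficiently divisible degree. The characters $\theta_i$ extend to characters $\bar\theta_i$ of $1+\gh_i\otimes\OO_L$ with the following property. Take nonzero idempotents in $\gB_1\otimes\OO_L$ and $\gB_2\otimes\OO_L$ lying under the same primitive idempotent of $E\otimes L$. In the corners of $A_i\otimes L$ which they cut out, $\beta$ defines simple strata, whose lattices $\gh$ and $\gj$ are the corners of $\gh_i\otimes\OO_L$ and $\gj_i\otimes\OO_L$. The $\bar\theta_i$ restrict there to simple characters which are transfers of one another. For the primitive idempotents of $E\otimes L$ this is the construction of simple characters and their transfer \cite[\S\S3.2--3.3]{Sec1}. For smaller corners apply \cite[Th\'eor\`eme 2.17]{SS08}.

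\smallskip\noindent
(S5) \cite[Theorem 1.1]{HKSS}, \cite[\S5]{Chi}. The blocks of $\Rep_R(G)$ are distinguished by the endo-classes occurring in the cuspidal supports of their simple objects, counted with degrees. Parabolic induction and restriction respect these decompositions. The block $\Rep_R(G)_\Theta$, in which only $\Theta$ occurs, has the projective generator $\ind_J^G\eta$. Here $\eta$ is given an $R$-form, which exists because $\eta$ is monomial. In particular $\ind_U^{B^\times}R$ generates the level zero block $\Rep_R(B^\times)_0$.

\subsection{Discrete Series}

A discrete series is an irreducible, essentially square-integrable complex representation $\pi$. Its character $\chi_\pi$ is locally integrable; see \cite{Lem} for characteristic $p$. Let $u(\pi)$ be the number of unramified characters $\chi$ with $\chi\pi\cong\pi$.

\smallskip\noindent
(D1) \cite{DKV,Bad02,Dot}. Discrete series $\pi_1$, $\pi_2$ of $G_1$, $G_2$ \emph{correspond} if $\chi_{\pi_1}=\eps\chi_{\pi_2}$ on regular elliptic elements with the same reduced characteristic polynomial. This bijection commutes with twisting and preserves central characters and endo-classes. It multiplies Godement-Jacquet gamma factors by $\eps$, when no sign is built into their definition.

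\smallskip\noindent
(D2) \cite{Tad}, \cite[\S2]{Bad07}. For a discrete series $\pi$ of $G(k)$ there is a unique discrete series $\St_N(\pi)$ of $G(Nk)$ whose Jacquet module along $G(k)^N$ has the form $\bigotimes\pi\nu^{x_j}$, with real $x_j$ of sum zero. The map $\St_N$ is injective, and commutes with twisting and with the correspondence. We have $\St_N\St_{N'}=\St_{NN'}$, and every discrete series is $\St_N$ of a cuspidal one. If $\pi_0$ is cuspidal on $G(1)$, then along $\prod G(k_j)$ we have
\begin{equation}\label{segment}
r_P\St_k(\pi_0)=\bigotimes_j\St_{k_j}(\pi_0)\nu^{ax_j},\qquad x_j=\tfrac12\Bigl(\sum_{i>j}k_i-\sum_{i<j}k_i\Bigr).
\end{equation}
The integer $a$ depends only on the transfer of $\pi_0$ to the split group. For the trivial character of $D^\times$ it equals $d$, and $\St_k(1)$ is the Steinberg representation $\St$.

\smallskip\noindent
(D3) \cite{SZ,GSZ}. Let $\tau$ be a level zero discrete series of $B^\times$. Then $u=u(\tau)$ divides $m$. Let $E_u/E$ be unramified of degree $u$. The transfer of $\tau$ to a division algebra is induced from a subgroup of index $u$, by way of a tame character $\xi$ of $E_u^\times$ whose $u$ conjugates are distinct on units. The orbit of $\xi$ determines $\tau$, and twisting by a tame $\chi$ multiplies $\xi$ by $\chi\circ N_{E_u/E}$. By the formula for an induced character, if $y$ is regular elliptic and $E[y]\supset E_u$, then
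\begin{equation}\label{levelzero}
\chi_\tau(y)=(-1)^{g-1}\sum_{\gamma\in\Gal(E_u/E)}\xi^\gamma\bigl(N_{E[y]/E_u}y\bigr).
\end{equation}
If $\tau$ is cuspidal, then $\tau^U$ is irreducible under $\gK$ and $\tau=\ind_{\gK}^{B^\times}\tau^U$. In that case $g$ divides $u$, because $v_E(\Nrd\gK)=g\Z$.

\section{Hecke algebras and reduction to level zero}

\subsection{Integrality}

\begin{lemma}\label{unique}
Any two support-preserving isomorphisms are related by $t'(f_y)=\chi(\Nrd y)t(f_y)$ for a tame character $\chi$ of $E^\times$, and every such $\chi$ occurs.
\end{lemma}

\begin{proof}
Write $t'(f_y)=c(y)t(f_y)$. Since $f_{xy}$ has a positive coefficient in $f_x*f_y$, we have $c(xy)=c(x)c(y)$. Thus $c$ is a character of $B^\times$ trivial on $U$. The converse is clear.
\end{proof}

The formula $\kappa(yj)=t(f_y)(yj)$, for $y\in\gK$ and $j\in J$, defines an extension $\kappa$ of $\eta$ to $\gK J$. Call $t$ \emph{normalized} if the scalar $\kappa(\varpi_F)$ is a root of unity. An unramified twist makes this scalar equal to 1.

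\begin{prop}\label{integral}
A normalized $t$ commutes with the involutions $\phi^*(x)=\phi(x^{-1})^*$. It restricts to an isomorphism $\HH_{0,R}\to\HH_R$ between the algebras of functions defined over $R$.
\end{prop}

\begin{proof}
By Lemma~\ref{unique}, $t(f_y)^*=\chi(\Nrd y)t(f_{y^{-1}})$ for some $\chi$. Evaluating $t(f_y)*t(f_y)^*$ at 1 shows that $\chi$ is positive. Taking $y=\varpi_F$ then shows that $\chi=1$.

The functions in $\HH_R$ supported on $JyJ$ are identified with the invariants of a finite $p$-group acting on $\End_R\eta$. They form a free module of rank one; let $b_y$ be a generator. Write $t(f_y)=c(y)b_y$, and regard $c(y)$ as an element of $\C^\times/R^\times$. We must show that $c=1$.

The trace pairing between the invariants for $y$ and for $y^{-1}$ is perfect, since $p\in R^\times$. The numbers $\dim\eta$, $\#(JyJ/J)$ and $\#(UyU/U)$ are powers of $p$. Hence the scalars $(b_y*b_{y^{-1}})(1)$ and $(f_y*f_{y^{-1}})(1)$ are units, and $c(y)c(y^{-1})=1$.

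Suppose the coefficient of $f_{xy}$ in $f_x*f_y$ is a power of $p$. Applying $t$ gives $c(xy)\in c(x)c(y)R$. The same holds for the pair $(y^{-1},x^{-1})$, so $c(xy)=c(x)c(y)$. This applies when $x$ or $y$ lies in $\gK$. We claim that it also applies when both are diagonal. With $\vol U=1$, the coefficient is
$$[U:U\cap xUx^{-1}]\cdot\vol\bigl(x^{-1}Ux\cap U\cdot yUy^{-1}\bigr).$$
Choose an Iwahori decomposition $U=U^+U^0U^-$ in which $y$ contracts $U^+$. Then $U\cdot yUy^{-1}=U^+U^0(yU^-y^{-1})$. The intersection with $x^{-1}Ux$ can be taken factor by factor, so its volume is a power of $p$, as claimed.

Thus $c$ is a homomorphism on $\gB^\times$ and on the diagonal subgroup. Its target is torsion-free, so it is trivial on $\gB^\times$ and hence $\gB^\times$-biinvariant. By the Cartan decomposition and invariance under permutations, $c$ factors through a homomorphism on $v_E(\Nrd B^\times)=\Z$. Finally $c(\varpi_F)=1$ forces $c=1$.
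\end{proof}

By (S5), a normalized $t$ gives an equivalence
$$\Phi\colon\Rep_R(G)_\Theta\longrightarrow\Rep_R(B^\times)_0,\qquad(\Phi V)^U=\Hom_J(\eta,V).$$
Over $\C$ any support-preserving $t$ gives one. By the definition of $\kappa$, the $\theta$-eigenspace of $V$ is
\begin{equation}\label{eigenspace}
V^\theta\cong\kappa\otimes(\Phi V)^U
\end{equation}
as a representation of $\gK J$. For a tame character $\chi$ of $F^\times$ we have $\Phi(\chi V)=(\chi\circ N_{E/F})\Phi V$.

The functor $\Phi$ matches the discrete series. To see this we may assume that $t$ is normalized and that $\pi$ is irreducible with unitary central character. Then $\pi$ is square-integrable exactly when $\sum_y\|f_y|_{(\Phi\pi)^U}\|^2/\|t(f_y)\|^2$ converges, the sum being over double cosets modulo $\varpi_F^\Z$. The same holds for $\Phi\pi$ with $\|f_y\|^2$ in the denominator, and the two $L^2$-norms are proportional by Prop.~\ref{integral}. The twisting rule gives $u(\pi)=f\cdot u(\Phi\pi)$.

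\subsection{Jacquet functors}

\begin{lemma}\label{jacquet}
Choose support-preserving isomorphisms for $G(k)$ and for the factors of $M=\prod G(k_j)$. There are tame characters $\chi_j$ of $E^\times$ such that
$$r_P\Phi V\cong\Bigl(\bigotimes\chi_j\Bigr)\otimes\Phi\,r_PV,$$
naturally in the admissible complex representation $V$ of the block. In particular $\Phi$ matches the cuspidal representations.
\end{lemma}

\begin{proof}
Let $S$ be the semigroup of elements of $M\cap B^\times$ which are positive, in the sense of \cite[\S6]{BK}, for both $J_P$ and $U$. Let $\HH^+\subset\HH(M,\eta_M)$ and $\HH_0^+\subset\HH(M\cap B^\times,M\cap U)$ be spanned by the functions supported on double cosets of elements of $S$. By (S3) and \cite[(6.12)]{BK}, extending functions from $M$ gives injective multiplicative maps $\HH^+\to\HH(G,\eta_P)\cong\HH$ and $\HH_0^+\to\HH_0$. These respect the lines indexed by $y\in S$. So $t$ induces a support-preserving isomorphism $\HH_0^+\to\HH^+$.

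Let $z\in S$ be strongly positive and central in $M$. Inverting $f_z$ gives a support-preserving isomorphism $t_M$ of the full Hecke algebras of the Levi subgroups. By Jacquet's lemma \cite{Bus}, inverting $f_z$ on $\Hom_{J_P}(\eta_P,V)$ gives $\Hom_{J_M}(\eta_M,r_PV)$, up to a fixed unramified twist. The same holds for $B^\times$. It remains to compare $t_M$ with the chosen isomorphisms by the argument of Lemma~\ref{unique}. For the last claim, note that by (S5) all other standard Jacquet functors vanish on the block.
\end{proof}

\begin{prop}\label{coherent}
Fix a normalized $t$ for $G(1)$, and let $\pi_0=\Phi^{-1}(1)$. For each $k$ there is a unique $t$ with $\Phi\St_k(\pi_0)=\St$, and it is normalized. With these choices:
\begin{enumerate}
\item The characters in Lemma~\ref{jacquet} are $\chi_j=\nu^{(d-a)x_j}$, in the notation of Eq.~\ref{segment}.
\item $\Phi\St_N(\pi)=\St_N(\Phi\pi)$ for every discrete series $\pi$ of the block.
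\end{enumerate}
\end{prop}

\begin{proof}
For any $t$, the discrete series $\Phi\St_k(\pi_0)$ has a character as its minimal Jacquet module, so it is a twist of $\St$. Distinct twists of $\St$ are not isomorphic, so Lemma~\ref{unique} gives existence and uniqueness. Comparing central characters in Eq.~\ref{eigenspace} shows that $t$ is normalized. Claim (1) follows by applying Lemma~\ref{jacquet} to Eq.~\ref{segment}. Claim (2) follows from (1) and the characterization of $\St_N$ in (D2).
\end{proof}

We call such a family of isomorphisms \emph{coherent}.

\section{Linking orders and the Fourier transform}

In this section we assume Eq.~\ref{star}. Identify the centralizers of $E$ in $A_1$ and $A_2$ with a single algebra $B$, and let $\Delta\colon B\to A_1\times A_2$ be the diagonal map. Choose normalized isomorphisms $t_1$, $t_2$, and put $\Psi=\Phi_1^{-1}\Phi_2$.

\subsection{Linking Orders}

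Define the \emph{linking order} $\LL$ and the group $\KK$ by
$$\LL=\Delta(\gB)+\gj_1\times\gj_2,\qquad\KK=\Delta(\gK)\LL^\times.$$
By (S1), $\LL$ is an order, and $\LL^\times=\Delta(\gB^\times)(J_1\times J_2)$. Let $\rho$ be the restriction of $\kappa_1\otimes\check\kappa_2$ to $\KK$. It is defined over $R$.

The algebra $\HH_{0,R}$ acts on the left of $\ind_{J_1}^{G_1}\eta_1$ through $t_1$. It acts on the right of $\ind_{J_2}^{G_2}\check\eta_2$ through $t_2$ and transposition. Put
$$\Pi=\ind_{J_2}^{G_2}\check\eta_2\otimes_{\HH_{0,R}}\ind_{J_1}^{G_1}\eta_1.$$

\begin{prop}\label{kernel}
Let $\pi_i$ be irreducible complex representations of $G_i$.
\begin{enumerate}
\item $\Pi$ is a quotient of $\ind_\KK^{G_1\times G_2}\rho$, and equals it if $B$ is a division algebra.
\item $\Psi V=(\Pi\otimes_RV)_{G_2}$. Thus $\Hom(\Pi,\pi_1\otimes\check\pi_2)$ is a line if $\pi_2$ lies in the block and $\pi_1=\Psi\pi_2$, and is zero otherwise.
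\item If $\pi_1$ or $\pi_2$ is cuspidal, the same is true of $\Hom_\KK(\rho,\pi_1\otimes\check\pi_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Frobenius reciprocity, the tensor product over the subalgebra $R[\gK/U]$ represents the functor $\Hom_\KK(\rho,-)$. This proves (1). The $G_2$-coinvariants of $\ind\check\eta_2\otimes V$ form the $\HH_{0,R}$-module $\Hom_{J_2}(\eta_2,V)$, which proves (2).

For (3) we may assume that both $\pi_i$ lie in the blocks. Put $\tau_i=\Phi_i\pi_i$. By Eq.~\ref{eigenspace} the space in question is $\Hom_\gK(\tau_2^U,\tau_1^U)$. Both representations of $\gK$ are semisimple. By (D3), one of them is irreducible and induces the corresponding $\tau_i$, so the claim follows from Frobenius reciprocity.
\end{proof}

\subsection{The Fourier transform of $\rho$}

Assume $\beta\neq0$. Give $A_i$ the measure which is self-dual for $\psi\circ\trd$, and put $\psi_{\mathbf A}(x_1,x_2)=\psi(\trd x_1-\trd x_2)$. The integral below is a sum over a finite quotient ring of $\LL$, and is a Gauss sum of the kind studied in \cite{BF}.

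\begin{Theorem}\label{fourier}
There is a constant $w$ of absolute value 1 such that
$$\int_{\LL^\times}\rho(v)^{-1}\psi_{\mathbf A}(vx)\,dv=\begin{cases}w\,\nu(\beta)^{-n}\rho(x),&x\in\Delta(\beta)\LL^\times,\\0,&\text{otherwise.}\end{cases}$$
For every irreducible complex $\pi$ in the block of $G_2$ we have $\gamma(s,\Psi\pi,\psi)=w\,\gamma(s,\pi,\psi)$.
\end{Theorem}

\begin{proof}
First work in one algebra, and put $\phi(x)=\int_J\eta(j)^{-1}\psi(\trd jx)\,dj$. This function is $\eta$-biequivariant. For $z\in\gP^l$, (S1) gives $\eta(j+z)=\eta(j)\psi(\trd\beta z)$. Hence $\phi$ is supported in $\beta+\gP^{1-l}=\beta(1+\gP)$. It is also supported in $JB^\times J$, and the intersection of these two sets is $\beta J$. Therefore
\begin{equation}\label{gauss}
\phi=w_i\,\nu(\beta)^{-n/2}\,\kappa\cdot1_{\beta J}
\end{equation}
for some scalar $w_i$. Since $\kappa$ is unitary, the Plancherel formula gives $|w_i|=1$.

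For $y\in\gB^\times$, the analogous integral of $\kappa^{-1}$ over $yJ$ is $\phi(xy)\kappa(y)^{-1}$. This equals $w_i\nu(\beta)^{-n/2}\kappa(x)$ if $xy\in\beta J$, and vanishes otherwise. Tensor this formula for $A_1$ with its complex conjugate for $A_2$, and sum over $y\in\gB^\times/U$. We obtain the first claim with $w=w_1/w_2$.

The functional equation of \cite{GJ} reads
$$\int_G\hat\varphi(x)\pi(x)^{-1}\nu(x)^{\frac{n+1}2-s}d^\times x=\gamma(s,\pi,\psi)\int_G\varphi(x)\pi(x)\nu(x)^{\frac{n-1}2+s}d^\times x.$$
Take $\varphi=1_J\cdot\tr\eta^{-1}$, and evaluate both sides on $\pi^\theta$. By Eqs.~\ref{eigenspace} and~\ref{gauss} and Schur orthogonality,
$$\gamma(s,\pi,\psi)=w_i\,\omega_{\Phi\pi}(\beta)^{-1}\nu(\beta)^{1/2-s},$$
where $\omega_{\Phi\pi}$ is the central character of $\Phi\pi$. The second claim follows.
\end{proof}

\section{Construction of the Jacquet-Langlands equivalence}

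We do not assume Eq.~\ref{star} again until Section~\ref{conclusion}. Objects attached to $A_i$ carry the subscript $i$.

\subsection{Matching elliptic cosets}

Let $T/E$ be a field extension of degree $m$. Call a uniformizer $y$ of $T$ \emph{primitive} if the residue $\zeta$ of $y^{e(T/F)}/\varpi_F$ generates $\kk_T$ over $\kk_F$. Suppose $y$ is primitive and $T$ is embedded in each $B_i$ with $T^\times\subset\gK_i$. Then every element of $y(1+\gP_i)$ generates a field of degree $n$ over $F$. Indeed, the field generated by any of its eigenvalues has ramification index and residue degree at least those of $T/F$.

\begin{prop}\label{matching}
There are $y_i\in yJ_i$, with $\tr\kappa_1(y_1)\neq0$, such that all corresponding discrete series $\pi_1$, $\pi_2$ satisfy
$$\tr\bigl(y_1\mid\pi_1^{\theta_1}\bigr)=\eps\tr\bigl(y_2\mid\pi_2^{\theta_2}\bigr).$$
\end{prop}

\begin{proof}
Give compact groups volume 1. For $x\in yJ_i$, let $\mu_i(x)$ be the image of the measure $\theta_i(h)^{-1}dh$ under the map sending $h\in H_i$ to the reduced characteristic polynomial of $xh$. We have $\tr(x\mid\pi_i^{\theta_i})=\int\theta_i(h)^{-1}\chi_{\pi_i}(xh)\,dh$, and almost every $xh$ is regular elliptic. So it suffices to arrange that $\mu_1(y_1)=\mu_2(y_2)$.

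Let $K/F$ be the maximal unramified subextension of $T$, and let $C_i$ be its centralizer in $A_i$. A subscript $K$ will denote intersection with $C_i$.

\emph{Step 1: descent to $K$.} Let $\Gamma$ be $H_i$ or $J_i$, and let $x\in yJ_{i,K}$. Filter $\Gamma$ by the groups $\Gamma^j=\Gamma\cap(1+\gP_i^j)$. The lattices $\gh_i\cap\gP_i^j$ and $\gj_i\cap\gP_i^j$ are $\OO_K$-bimodules, and $K/F$ is unramified. Hence each graded piece is the sum of the part coming from $\Gamma_K$ and a complement on which $\ad\zeta-1$ is invertible. On graded pieces $\ad\zeta$ is a power of $\ad y$, so $\ad y-1$ is also invertible on the complement. By successive approximation, the conjugation map
$$\Gamma\times_{\Gamma_K}x\Gamma_K\longrightarrow x\Gamma$$
is surjective. Modulo $\Gamma^j$ both sides have the same cardinality, so the map preserves measure.

Since $\eta_1(J_1)$ spans $\End\eta_1$, the function $\tr\kappa_1$ does not vanish identically on $yJ_1$. Taking $\Gamma=J_1$, we find $y_1\in yJ_{1,K}$ with $\tr\kappa_1(y_1)\neq0$. Taking $\Gamma=H_i$, we see that for $x\in yJ_{i,K}$ the measure $\mu_i(x)$ can be computed with $H_{i,K}$ in place of $H_i$. It is then enough to compare reduced characteristic polynomials over $K$, since these determine the ones over $F$.

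\emph{Step 2: a common character.} Take $L\supset K$ as in (S4). By the Skolem-Noether theorem, identify $C_1\otimes_KL$ with $C_2\otimes_KL$ in a way that is the identity on the field $T_L=T\otimes_KL$. The corners cut out by the primitive idempotents of $K\otimes_FL$ are the Frobenius twists of $C_i\otimes_KL$, so they are identified as well. In each corner the relevant twist of $T_L$ is a maximal subfield, and therefore normalizes only one lattice chain. By (S4), our identification matches the lattices $\gh$ and $\gj$ and the characters $\bar\theta_i$ in each corner.

Let $H(L)\subset J(L)$ be the resulting subgroups of $(C_1\otimes_KL)^\times$. Pull the characters on the corners back to $H(L)$ along the Frobenius twists, and multiply them. The product restricts to $\theta_i$ on $H_{i,K}$ for both $i$. It is normalized by $T_L^\times J(L)$, and its level is bounded independently of $L$.

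As $L$ grows, the characters with these properties form an inverse system of finite nonempty sets. Passing to the completion $\breve K$ of the maximal unramified extension of $K$, we obtain a field $\breve T$, groups $\breve H\subset\breve J$, and a character $\breve\theta$ of $\breve H$. It is normalized by $\breve T^\times\breve J$ and restricts to both $\theta_i$.

\emph{Step 3: commuting pairs.} Let $\sigma$ be the Frobenius automorphism defining the $K$-form $C_1$. The one defining $C_2$ agrees with $\sigma$ on $\breve T$, so it equals $\ad(b)\sigma$ with $b\in\breve T^\times$. Every unit of $\breve T$ has the form $v^{-1}\sigma(v)$. Changing the identification by some $\ad v$, we may assume that $b=y^r$ for an integer $r$.

We work in the group $(y^\Z\breve J)\rtimes\sigma^\Z$. Put $\sigma'=y_1^r\sigma$. By Lang's theorem, applied to the graded pieces, some $v\in\breve J$ conjugates $\sigma'$ to $y^r\sigma$. Put $y_2=vy_1v^{-1}$. Since $y_1$ commutes with $\sigma'$, we have $y_2\in yJ_{2,K}$. Conjugation by $v$ carries $\breve H^{\sigma'}$ to $H_{2,K}$ and preserves $\breve\theta$. It remains to compare the cosets $y_1\breve H^\sigma$ and $y_1\breve H^{\sigma'}$.

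Let $\varphi(y_1h)$ be $\breve\theta(h)^{-1}$ times a function of the characteristic polynomial of $y_1h$ modulo a power of $\varpi_F$. Then $\varphi$ is a function on $y_1\bar H$, invariant under conjugation by $\bar H$, where $\bar H$ is the quotient of $\breve H$ by a small congruence subgroup. For $s\in\{\sigma,\sigma'\}$, let $X_s$ be the set of commuting pairs $(s',x)\in\bar Hs\times y_1\bar H$. By Lang's theorem, $\bar H$ acts transitively on $\bar Hs$ by conjugation, and the finite stabilizer $\bar H^s$ is the image of $\breve H^s$. Hence
$$\frac1{\#\bar H^s}\sum_{h\in\bar H^s}\varphi(y_1h)=\sum_{(s',x)\in\bar H\backslash X_s}\frac{\varphi(x)}{\#\mathrm{Stab}(s',x)}.$$
The map $(s',x)\mapsto(x^rs',x)$ is an $\bar H$-equivariant bijection $X_\sigma\to X_{\sigma'}$. The two averages are therefore equal.
\end{proof}

\subsection{Cuspidal representations}\label{cuspsection}

Choose a coherent family for $A_1$, with $\pi_{0,1}=\Phi_1^{-1}(1)$. By (D1) and (D2), $\St_{g_1}(\pi_{0,1})$ corresponds to some $\St_j(\pi')$, where $\pi'$ is cuspidal on some $G_2(k)$, has endo-class $\Theta$, and satisfies $u(\pi')=f$. Then $u(\Phi_2\pi')=1$. By (D3), $k=1$ and $\Phi_2\pi'$ is a character. We may therefore choose the coherent family for $A_2$ so that $\pi_{0,2}=\pi'$. It is normalized, because central characters are preserved. With these choices $\Phi_1^{-1}\St$ and $\Phi_2^{-1}\St$ correspond, on $G_1(Ng_1)$ and $G_2(Ng_2)$, for every $N$.

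\begin{prop}\label{cuspidal}
Let $\pi_1$, $\pi_2$ be corresponding discrete series of endo-class $\Theta$. Put $\tau_i=\Phi_i\pi_i$ and $u=u(\tau_1)=u(\tau_2)$. If $g_1$ and $g_2$ divide $u$, then $\tau_1$ and $\tau_2$ correspond.
\end{prop}

\begin{proof}
The hypothesis says that $s=m/u$ divides $d_1$ and $d_2$. Primitive elements may be scarce in degree $n$, so we work in degree $Nn$ for large $N$. Let $\xi_i$ be the character attached to $\St_N(\tau_i)$ by (D3).

Let $x\in E_u^\times$ have valuation $N$, and put $Q=\#\kk_{E_{Nu}}$. Modulo principal units, there are $(Q-1)/\#\kk_{E_u}^\times$ uniformizers $z$ of $E_{Nu}$ with norm $x$. For at most $2e\sqrt Q$ of them, the residue of $z^e/\varpi_F$ fails to generate $\kk_{E_{Nu}}$ over $\kk_F$. So once $N$ is large, independently of $x$, we can choose $z$ for which this residue is a generator. Put $T=E_{Nu}[y]$, where $y^s=(-1)^{s-1}z$. Then $y$ is primitive and $N_{T/E_u}y\equiv x$.

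Embed $T$ in $M_{Ng_i}(D_i)$. The hereditary order normalized by $T^\times$ has $\OO_{D_i}$-period $s/\gcd(s,d_i)=1$ \cite[Th\'eor\`eme 1.7]{SS08}. So we may assume that $T^\times\subset\gK_i$.

For $y'\in yU_i$, the residue of $y'^s/\varpi_E$ is that of $y^s/\varpi_E$. Hence $E[y']$ has the same ramification index and residue degree as $T$, and the norm of $y'$ to $E_u$ is conjugate to $x$ modulo principal units. Averaging Eq.~\ref{levelzero} over $yU_i$ gives
$$\tr\bigl(y\mid\St_N(\tau_i)^{U_i}\bigr)=(-1)^{Ng_i-1}\sum_\gamma\xi_i^\gamma(x).$$
Now apply Prop.~\ref{matching} and Eq.~\ref{eigenspace} to the pair $\Phi_i^{-1}\St$. We find
\begin{equation}\label{kappatrace}
(-1)^{Ng_1}\tr\kappa_1(y_1)=\eps^N(-1)^{Ng_2}\tr\kappa_2(y_2)\neq0.
\end{equation}
Apply them next to the pair $\St_N(\pi_i)$, using Prop.~\ref{coherent}(2), and divide by Eq.~\ref{kappatrace}. The result is
$$\sum_\gamma\xi_1^\gamma(x)=\sum_\gamma\xi_2^\gamma(x)\quad\text{for all }x\in\varpi_E^N\OO_{E_u}^\times.$$
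By linear independence of characters, after conjugation $\xi_1$ and $\xi_2$ agree on units, and $c=\xi_2(\varpi_E)/\xi_1(\varpi_E)$ satisfies $c^N=1$.

Let $\chi$ be unramified with $\chi(\varpi_E)^u=c$. Then $\St_N(\chi\tau_1)$ corresponds to $\St_N(\tau_2)$, so $\chi\tau_1$ corresponds to $\tau_2$. This last condition determines $\chi^u$, so $c$ is independent of $N$. Using both $N$ and $N+1$ gives $c=1$, and therefore $\chi\tau_1\cong\tau_1$.
\end{proof}

This already gives the analogue of the level zero construction of \cite{Wei}, with the order $(\gB_1+\gj_1)\times(\gB_2+\gj_2)$.

\begin{Cor}\label{allcuspidal}
Let $\Theta$ vary, and let $(\tau_1,\tau_2)$ run over the corresponding pairs of cuspidal level zero representations of $B_1^\times$, $B_2^\times$. An irreducible representation $\pi_1\otimes\check\pi_2$ contains one of the representations $(\kappa_1\otimes\tau_1^{U_1})\otimes(\kappa_2\otimes\tau_2^{U_2})^\vee$ if and only if $\pi_1$ and $\pi_2$ are cuspidal and correspond.
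\end{Cor}

\begin{proof}
By Eq.~\ref{eigenspace} and (D3), containment means that $\Phi_i\pi_i=\tau_i$ for both $i$. In either direction $g_1$ and $g_2$ divide $u$, and we apply Prop.~\ref{cuspidal} to $\pi_1$ and its transfer.
\end{proof}

\subsection{Completing the construction}\label{conclusion}

\begin{Theorem}\label{construction}
Assume Eq.~\ref{star}. There are normalized $t_1$, $t_2$, with $t_1t_2^{-1}$ uniquely determined, for which the following hold.
\begin{enumerate}
\item $\Psi\colon\Rep_R(G_2)_\Theta\to\Rep_R(G_1)_\Theta$ is an $R[F^\times]$-linear equivalence, and it induces the Jacquet-Langlands correspondence on discrete series.
\item On complex representations of finite length, $\Psi$ commutes with parabolic induction. It preserves the Langlands parameters of irreducible complex representations.
\item For irreducible complex $\pi_i$, the representation $\pi_1\otimes\check\pi_2$ is a quotient of $\Pi\otimes\C$ if and only if the $\pi_i$ lie in the blocks and have the same Langlands parameter. The multiplicity is then one. If either $\pi_i$ is cuspidal, an equivalent condition is that $\pi_1\otimes\check\pi_2$ contain $\rho$.
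\item If $\Theta$ is nontrivial, the constant $w$ in Theorem~\ref{fourier} is $\eps$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Take the coherent families of Section~\ref{cuspsection}. Now $g_1=g_2$, so $\pi_{0,1}$ and $\pi_{0,2}$ correspond, and Prop.~\ref{cuspidal} applies to $A_1(k)$ and $A_2(k)$ for every $k$. The restriction of $\kappa_i$ to $F^\times$ is the central character of $\Phi_i^{-1}\St$. It is independent of $i$, so $\Psi$ is $R[F^\times]$-linear.

Let $\pi_2$ be cuspidal on $G_2(k)$, with transfer $\pi_1$. Then $k$ divides $u(\Phi_2\pi_2)$, so Prop.~\ref{cuspidal} gives $\Phi_1\pi_1=\Phi_2\pi_2$, that is, $\pi_1=\Psi\pi_2$. Both $\Psi$ and the correspondence commute with $\St_N$, and (1) follows. Uniqueness follows from Lemma~\ref{unique}, because a nontrivial twist moves $\St$.

The integers $a$ and $d$ in Prop.~\ref{coherent}(1) are the same for $A_1$ and $A_2$. Hence $\Psi$ commutes with Jacquet functors, and by adjunction with parabolic induction. It therefore sends the Langlands quotient of $\delta_1\times\dots\times\delta_r$ to that of $\Psi\delta_1\times\dots\times\Psi\delta_r$. The parameter of such a quotient is by definition the sum of the parameters of the transfers of the $\delta_j$ to split groups. This proves (2). Claim (3) is now Prop.~\ref{kernel}. Claim (4) follows from Theorem~\ref{fourier} and (D1), applied to any one discrete series.
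\end{proof}

\begin{rmk}
Extending scalars gives equivalences over $\overline{\Z}_\ell$ and $\Fl$ for every $\ell\neq p$. All irreducible $\ell$-modular representations in the two blocks are thereby matched, compatibly with decomposition numbers and $\Ext$ groups.
\end{rmk}

\section{The Hasse invariant as an obstruction}

\subsection{Twisted periodicity}

Let $B=M_g(D)$ with $d\geq3$, and put $q=\#\kk_E$. Choose $\varpi_D$ with $\varpi_D^d=\varpi_E$. It acts on $\kk_D$ by $x\mapsto x^{q^h}$, and the class $h\in(\Z/d\Z)^\times$ determines $D$.

Assume for now that $(q,m)\neq(2,6)$. By Zsigmondy's theorem there is a prime $\ell$ modulo which $q$ has order $m$; it does not divide $m$. Let $c\geq1$ be prime to $\ell$, and let $\Omega'$ be a field containing $\Fl$. For $\zeta\in\Fl$ with $\zeta^m=1$, put $\chi_\zeta=\zeta^{v_E\circ\Nrd}$. We compute $\Ext$ in the category of level zero $\Omega'$-representations of $B^\times/\varpi_E^{c\Z}$.

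\begin{lemma}\label{period}
Let $X$ be a bounded complex in this category, and let $\gamma$ be an automorphism of $\Omega'/\Fl$. For all large $i$:
\begin{enumerate}
\item $\Ext^{i+2g}(X,\gamma X\otimes\chi_{q^h})\cong\Ext^i(X,X)$.
\item If $X$ is the trivial representation and $2m$ divides $i$, then $\Ext^i(X,X)\neq0$, while $\Ext^{i+2g}(X,X\otimes\chi_\zeta)=0$ unless $\zeta^g=q^{gh}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\GG$ be the finite group $\gK/U\varpi_E^{c\Z}$. A level zero representation $V$ has a resolution of length $g-1$ by chains on the building \cite[Theorem 2.4]{MeS}. The term of degree zero is $\ind_\gK V^U$. The other terms are induced from representations of finite quotients of the stabilizers of facets of positive dimension. These quotients have order prime to $\ell$, because $\ell$ divides neither $cm$ nor the order of a proper Levi subgroup of $\GL_g(\kk_D)$. Those terms are therefore projective. Hence the natural map
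$$\Ext^i(X,Y)\longrightarrow\Ext^i_\GG(X^U,Y^U)$$
is bijective for large $i$, first for representations and then for bounded complexes.

Projective $\Omega'[\GG]$-modules are injective. Truncating a projective resolution, we may thus replace $X^U$ by a single module $W$ in large degrees.

The Sylow $\ell$-subgroup $S$ of $\GG$ is cyclic, and lies in the multiplicative group of a maximal subfield $\kk'$ of $M_g(\kk_D)$. The module $W$ is a summand of $\ind_S^\GG W$, and $W|_S$ is a sum of Jordan blocks. By the Krull-Schmidt-Warfield theorem, $W$ is a sum of modules defined over $\Fl$. So $\gamma W\cong W$.

Every nontrivial element of $S$ generates $\kk'$ over $\kk_E$, so distinct conjugates of $S$ meet trivially. In positive degrees $\Ext_\GG$ is therefore the space of invariants in $\Ext_S$ of the normalizer of $S$. An element of that normalizer lying over $\varpi_D^b\gB^\times$ acts on $\kk'$ by $x\mapsto x^{q^j}$. Here $j\equiv hb\pmod d$, and every $b$ occurs. Such an element acts on the line $H^{2r}(S,\Omega')$ by $q^{-rj}$. For $r=g$ this is $q^{-ghb}$, its value under $\chi_{q^h}^{-1}$. For $m\mid r$ it is 1. This proves (2). Cup product with a generator of $H^{2g}(S,\Omega')$ is bijective on $\Ext_S$ in positive degrees, which proves (1).
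\end{proof}

\begin{rmk}\label{exception}
If $(q,m)=(2,6)$, take $\ell=7$. When $d=6$, the group $S$ of order 7 is normal in $\GG$, and the lemma holds with the same computation.

When $d=3$ we have $\gB^\times/U=S\times\SL_2(\F_8)$, where now $S=\F_8^\times$. The cuspidal 7-modular representations of $\SL_2(\F_8)$ are its four projective representations of dimension 7. Restrict to the direct factor of the category in which $V^U$ is a sum of these. There the resolution has a single term, and
$$\Ext^i(V,V')=H^i\bigl(\GG/\SL_2(\F_8),\Hom_{\SL_2(\F_8)}(V^U,V'^U)\bigr).$$
The Sylow 7-subgroup of $\GG/\SL_2(\F_8)$ is the normal subgroup $S$, and $V^U$ is a summand of $\ind_S^\GG V^U$. So the proof of the lemma applies to this factor. In (2), take for $X$ the representation induced from an extension, trivial on $S$ and $\varpi_E$, of the Frobenius-stable cuspidal representation of $\SL_2(\F_8)$.

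Any other block contains a family of principal series with fixed central character. Thus this factor is the sum of the blocks with finite-dimensional Hecke algebra, a property preserved by derived equivalences.
\end{rmk}

\subsection{The criterion}

\begin{Theorem}\label{main}
Let $A_1$, $A_2$ be central simple $F$-algebras of degree $n$, and let $\Theta$ be an endo-class of degree dividing $n$. The following are equivalent:
\begin{enumerate}
\item $\deg(\Theta)(\inv A_1-\inv A_2)=0$.
\item There is an $R[F^\times]$-linear equivalence between $\Rep_R(G_1)_\Theta$ and $\Rep_R(G_2)_\Theta$ which induces the Jacquet-Langlands correspondence.
\item There is an $R[F^\times]$-linear triangulated equivalence between their bounded derived categories.
\end{enumerate}
\end{Theorem}

\begin{proof}
Theorem~\ref{construction} gives (1)$\implies$(2), and (2)$\implies$(3) is clear. Assume (3), and choose $t_i$ with $\kappa_i(\varpi_F)=1$. The level zero Hecke algebras of $B_1^\times$ and $B_2^\times$ are then derived equivalent as algebras over $R[z^{\pm1}]$, where $z$ acts as $\varpi_F$. They are free over this ring. By \cite[\S\S2--3]{Ric} they remain derived equivalent after base change to any field, and there the equivalence can be given by a complex of bimodules.

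Their complexifications over $R$ are also derived equivalent, and so have isomorphic centers. These centers have Krull dimensions $g_1$ and $g_2$. Hence $g_1=g_2=g$ and $d_1=d_2=d$. If $d\leq2$ then $B_1\cong B_2$. Assume $d\geq3$, and choose $\ell$ as above.

Base change to $\Fl(z)$, and then to a separable closure $\Omega$ of this field. Let $\mathcal C_i$ be the category of level zero $\Omega$-representations of $B_i^\times$ on which $\varpi_F$ acts as $z$. We obtain an equivalence $D^b(\mathcal C_1)\to D^b(\mathcal C_2)$ which commutes with $\Gal(\Omega/\Fl(z))$.

Put $\Omega'=\Omega(\lambda)$, where $\lambda^{em}=z$, and let $\mu=\lambda^{v_E\circ\Nrd}$. The extension $\Omega'/\Omega$ is purely inseparable and generated by $\lambda^m$, and its degree is the $\ell$-part of $e$. Let $c$ be the prime-to-$\ell$ part of $e(q-1)$. Counting dimensions gives
$$\Omega\bigl[E^\times/(1+\varpi_E\OO_E)\bigr]/(\varpi_F-z)\cong\prod_\omega\Omega',$$
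where $\omega$ runs over the $c$ tame characters $E^\times/\varpi_F^\Z\to\Fl^\times$, and the map to each factor is $\omega\cdot\mu|_{E^\times}$. Twisting by $\mu^{-1}$ therefore identifies $\mathcal C_i$ with the direct factor of the category of Lemma~\ref{period} on which $\varpi_F$ acts trivially.

Put $\zeta=q^{h_2}$, and choose an automorphism $\gamma$ of $\Omega'/\Fl(\lambda^m)$ with $\gamma\lambda=\zeta\lambda$. It preserves $\Omega$. Since $\gamma\mu=\mu\chi_\zeta$, its action on $\mathcal C_i$ becomes $X\mapsto\gamma X\otimes\chi_\zeta$ after twisting. Our equivalence commutes with this operation.

Let $X$ be the representation of $B_1^\times$ in Lemma~\ref{period}(2), or in Remark~\ref{exception}, and let $X'$ be its image. Let $i$ be a large multiple of $2m$. Then $\Ext^i(X',X')\cong\Ext^i(X,X)\neq0$. Part (1) of the lemma for $B_2$ gives $\Ext^{i+2g}(X',\gamma X'\otimes\chi_\zeta)\neq0$. Since $\gamma X\cong X$, we get $\Ext^{i+2g}(X,X\otimes\chi_\zeta)\neq0$. Part (2) for $B_1$ now gives
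$$q^{gh_1}\equiv q^{gh_2}\pmod\ell.$$
The order of $q^g$ modulo $\ell$ is $d$, except that it is 3 when $(q,g,d)=(2,1,6)$. The $h_i$ are units modulo $d$, so in every case $h_1=h_2$. Thus $B_1\cong B_2$, which is (1).
\end{proof}

\subsection{The remaining blocks}

A general block is indexed by distinct endo-classes $\Theta_1,\dots,\Theta_r$ together with degrees $n_1+\dots+n_r=n$.

\begin{Theorem}\label{allblocks}
Suppose these data index a block of $\Rep_R(G_1)$ and a block of $\Rep_R(G_2)$. There is an $R$-linear equivalence between the two blocks which preserves the Langlands parameters of irreducible complex representations if and only if every $\Theta_j$ satisfies Eq.~\ref{star}.
\end{Theorem}

\begin{proof}
Let $M\subset G_i$ be a Levi subgroup with factors of degrees $n_j$. We claim that parabolic induction from the block $(\Theta_1,\dots,\Theta_r)$ of $M$ is an equivalence. It has an exact left adjoint, namely $r_P$ followed by projection to that block. The counit is an isomorphism, because the other terms of the geometric lemma lie in other blocks. Cuspidal representations with different endo-classes commute under parabolic induction \cite{MSd}, so the adjoint kills no simple object. Hence the unit is an isomorphism too.

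On irreducible complex representations this equivalence adds Langlands parameters. By Prop.~\ref{integral}, each of our two blocks is now the category of modules over a tensor product of $r$ level zero Hecke algebras. Sufficiency follows by applying Theorem~\ref{construction} to each factor.

Conversely, suppose an equivalence is given. The integer $g$ for the $j$th factor is the largest number of indecomposable summands in the $\Theta_j$-part of a parameter, so it is the same on both sides. Choose coherent families as in Section~\ref{cuspsection}. By Prop.~\ref{coherent}, the representations $\Phi_i^{-1}(1)$ of the $j$th factors are Langlands quotients with corresponding data, so they have the same parameter.

Consider the ideal annihilating all the modules $\tau\otimes1\otimes\dots\otimes1$, where $\tau$ is irreducible and complex. The equivalence matches these ideals on the two sides. Irreducible complex representations separate the elements of a Hecke algebra, so the quotient by this ideal is the first tensor factor. We obtain an $R$-linear equivalence between the blocks for $\Theta_1$ which preserves Langlands parameters. It preserves central characters, so by separation again it is $R[F^\times]$-linear. Theorem~\ref{main} gives Eq.~\ref{star} for $\Theta_1$, and the same argument applies to each $\Theta_j$.
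\end{proof}

\begin{thebibliography}{HKSS24}

\bibitem[Bad02]{Bad02} A.~I. Badulescu, \emph{Correspondance de Jacquet-Langlands pour les corps locaux de caract\'eristique non nulle}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem[Bad07]{Bad07} A.~I. Badulescu, \emph{Jacquet-Langlands et unitarisabilit\'e}, J. Inst. Math. Jussieu \textbf{6} (2007).

\bibitem[BF85]{BF} C.~J. Bushnell and A.~Fr\"ohlich, \emph{Non-abelian congruence Gauss sums and $p$-adic simple algebras}, Proc. London Math. Soc. \textbf{50} (1985).

\bibitem[BH05]{BH05} C.~J. Bushnell and G.~Henniart, \emph{Local tame lifting for $\GL(n)$. III}, J. Reine Angew. Math. \textbf{580} (2005).

\bibitem[BH11]{BH11} C.~J. Bushnell and G.~Henniart, \emph{The essentially tame Jacquet-Langlands correspondence}, Pure Appl. Math. Q. \textbf{7} (2011).

\bibitem[BH17]{BH17} C.~J. Bushnell and G.~Henniart, \emph{Explicit local Jacquet-Langlands correspondence: the non-dyadic wild case}, arXiv:1709.09609.

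\bibitem[BK98]{BK} C.~J. Bushnell and P.~C. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. \textbf{77} (1998).

\bibitem[BSS12]{BSS} P.~Broussous, V.~S\'echerre and S.~Stevens, \emph{Smooth representations of $\GL_m(D)$, V: endo-classes}, Doc. Math. \textbf{17} (2012).

\bibitem[Bus01]{Bus} C.~J. Bushnell, \emph{Representations of reductive $p$-adic groups: localization of Hecke algebras and applications}, J. London Math. Soc. \textbf{63} (2001).

\bibitem[BW13]{BW} M.~Boyarchenko and J.~Weinstein, \emph{Geometric realization of special cases of local Langlands and Jacquet-Langlands correspondences}, arXiv:1303.5795.

\bibitem[Chi18]{Chi} G.~Chinello, \emph{Blocks of the category of smooth $\ell$-modular representations of $\GL(n,F)$ and its inner forms: reduction to level 0}, Algebra Number Theory \textbf{12} (2018).

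\bibitem[Dat12]{Dat} J.-F. Dat, \emph{Un cas simple de correspondance de Jacquet-Langlands modulo $\ell$}, Proc. London Math. Soc. \textbf{104} (2012).

\bibitem[DF26]{DF} J.-F. Dat and J.~Fintzen, \emph{Parametrization and reduction to depth zero of $\overline{\Z}[1/p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.

\bibitem[DKV84]{DKV} P.~Deligne, D.~Kazhdan and M.-F. Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[Dot22]{Dot} A.~Dotto, \emph{The inertial Jacquet-Langlands correspondence}, J. Reine Angew. Math. \textbf{784} (2022).

\bibitem[DS23]{DS} B.~Drevon and V.~S\'echerre, \emph{D\'ecomposition en blocs de la cat\'egorie des repr\'esentations $\ell$-modulaires lisses de longueur finie de $\GL_m(D)$}, Ann. Inst. Fourier \textbf{73} (2023).

\bibitem[GJ72]{GJ} R.~Godement and H.~Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.

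\bibitem[GSZ01]{GSZ} M.~Grabitz, A.~J. Silberger and E.-W. Zink, \emph{Level zero types and Hecke algebras for local central simple algebras}, J. Number Theory \textbf{91} (2001).

\bibitem[Hen93]{Hen} G.~Henniart, \emph{Correspondance de Jacquet-Langlands explicite. I}, Progr. Math. 108, Birkh\"auser, 1993.

\bibitem[HKSS24]{HKSS} D.~Helm, R.~Kurinczuk, D.~Skodlerack and S.~Stevens, \emph{Block decompositions for $p$-adic classical groups and their inner forms}, arXiv:2405.13713.

\bibitem[IT14]{IT} N.~Imai and T.~Tsushima, \emph{Local Jacquet-Langlands correspondences for simple supercuspidal representations}, arXiv:1412.3523.

\bibitem[JL70]{JL} H.~Jacquet and R.~Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem[Lem04]{Lem} B.~Lemaire, \emph{Int\'egrabilit\'e locale des caract\`eres tordus de $\GL_n(D)$}, J. Reine Angew. Math. \textbf{566} (2004).

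\bibitem[MeS10]{MeS} R.~Meyer and M.~Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. \textbf{647} (2010).

\bibitem[MS14a]{MSd} A.~M\'inguez and V.~S\'echerre, \emph{Repr\'esentations lisses modulo $\ell$ de $\GL_m(D)$}, Duke Math. J. \textbf{163} (2014).

\bibitem[MS14b]{MSt} A.~M\'inguez and V.~S\'echerre, \emph{Types modulo $\ell$ pour les formes int\'erieures de $\GL_n$ sur un corps local non archim\'edien}, Proc. London Math. Soc. \textbf{109} (2014).

\bibitem[MS17]{MS17} A.~M\'inguez and V.~S\'echerre, \emph{Correspondance de Jacquet-Langlands locale et congruences modulo $\ell$}, Invent. Math. \textbf{208} (2017).

\bibitem[Ric91]{Ric} J.~Rickard, \emph{Derived equivalences as derived functors}, J. London Math. Soc. \textbf{43} (1991).

\bibitem[Rog83]{Rog} J.~Rogawski, \emph{Representations of $\GL(n)$ and division algebras over a $p$-adic field}, Duke Math. J. \textbf{50} (1983).

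\bibitem[S\'ec04]{Sec1} V.~S\'echerre, \emph{Repr\'esentations lisses de $\GL(m,D)$, I: caract\`eres simples}, Bull. Soc. Math. France \textbf{132} (2004).

\bibitem[S\'ec05]{Sec2} V.~S\'echerre, \emph{Repr\'esentations lisses de $\GL(m,D)$, II: $\beta$-extensions}, Compos. Math. \textbf{141} (2005).

\bibitem[SS08]{SS08} V.~S\'echerre and S.~Stevens, \emph{Repr\'esentations lisses de $\GL_m(D)$, IV: repr\'esentations supercuspidales}, J. Inst. Math. Jussieu \textbf{7} (2008).

\bibitem[SS19]{SS19} V.~S\'echerre and S.~Stevens, \emph{Towards an explicit local Jacquet-Langlands correspondence beyond the cuspidal case}, Compos. Math. \textbf{155} (2019).

\bibitem[SZ05]{SZ} A.~J. Silberger and E.-W. Zink, \emph{An explicit matching theorem for level zero discrete series of unit groups of $p$-adic simple algebras}, J. Reine Angew. Math. \textbf{585} (2005).

\bibitem[Tad90]{Tad} M.~Tadi\'c, \emph{Induced representations of $\GL(n,A)$ for $p$-adic division algebras $A$}, J. Reine Angew. Math. \textbf{405} (1990).

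\bibitem[Tok16]{Tok} K.~Tokimoto, \emph{Affinoids in the Lubin-Tate perfectoid space and special cases of the local Langlands correspondence}, arXiv:1609.02524.

\bibitem[Wei10]{Wei} J.~Weinstein, \emph{The local Jacquet-Langlands correspondence via Fourier analysis}, J. Th\'eor. Nombres Bordeaux \textbf{22} (2010), 483--512.

\end{thebibliography}

\end{document}
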